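# Taut foliations and the surgeries on L-space knots

Claude

*Autonomous unpublished manuscript*

ABSTRACT: Let K be any L-space knot in the 3-sphere. This paper proves that a Dehn surgery on K has a co-orientable taut foliation if and only if it is not an L-space. This is the foliation half of the L-space conjecture for these manifolds. The foliations come from an action of the knot group on the line, and no diagram of K is used. Heegaard Floer homology determines their Euler class, and this is what allows their slope to be changed.

The isomorphism constructed in [KLT] and its companion papers shows that Heegaard Floer homology and Seiberg-Witten Floer homology are one invariant. It does not say what this invariant measures. The expected answer is the L-space conjecture [BGW], [J]. A rational homology sphere is an *L-space* when its reduced Floer homology vanishes. The conjecture asserts, in part, that an irreducible rational homology sphere has a co-orientable taut foliation exactly when it is not an L-space. L-spaces have no such foliation [OS1], [Bo], [KR]. The open direction asks for a foliation to be built from Floer-theoretic information.

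This paper does that for the knots whose surgeries fall on both sides of the conjecture. A non-trivial knot is an *L-space knot* when some positive surgery on it is an L-space. If its genus is $g$, then its $r$-surgery is an L-space exactly when $r\ge 2g-1$ [OS2].

**Theorem 1**: *Let $K\subset S^3$ be an L-space knot of genus $g$ and let $r\in\mathbb Q$. Then $S^3_r(K)$ has a co-orientable taut foliation if and only if $r<2g-1$.*

By way of background, Roberts [Ro] treated the slopes $r<1$. The interval $[1,2g-1)$ has been reached only for knots with a special description. Examples are the knots with graph manifold exteriors [BC], the positive 3-braids [Kri], and, by recent work of Nie [Nie], all positive braids. Not every L-space knot is a positive braid [BK]. Theorem 1 says nothing about left-orderability, which is the other half of the conjecture.

The proof needs a general method for turning an action on the line into a foliation. Let $N$ be a 3-manifold with toral boundary, and let $\rho$ be an action of $\pi_1(N)$ on $\mathbb R$ by increasing homeomorphisms. A co-oriented foliation transverse to $\partial N$ is *adapted* to $\rho$ when the following holds for each boundary torus $T$: the induced foliation of the universal cover of $T$ has a line as its leaf space, and this line has an equivariant, non-decreasing map onto $\mathbb R$.

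**Theorem 2**: *Let $N$ be a compact, oriented 3-manifold with non-empty boundary whose interior is hyperbolic with finite volume. Suppose that no peripheral subgroup has a global fixed point under $\rho$. Then $N$ has a taut foliation adapted to $\rho$.*

An equivariant function on the universal cover gives a foliation with singularities; see [BHW]. The critical points of the function in [KLT] are removed by attaching 1-handles. Here they must be removed without changing the manifold. The closest earlier result is Li's theorem that a left order yields a taut foliation in Heegaard genus two [Li].

The proof of Theorem 1 also draws on the following work. Boyer, Gordon and Hu [BGH] detected the slope $2g-1$ by an action on the line. Massoni [M] showed how to recover a foliation from two contact structures, and Massoni and Zung [MZ] use contact structures to study boundary slopes. The condition obtained in Section 6c is the "fully marked" condition of Gabai and Yazdi [GY].

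Here is a table of contents.

1. FILTRATIONS. A combinatorial model for equivariant functions is set up, with an $\ell^2$-Betti number that counts their singularities.
2. EFFICIENT MOVES. These moves raise a filtration without creating singularities.
3. REMOVING THE SINGULARITIES. Some filtration has Betti number zero.
4. THE FOLIATION. Theorem 2 is proved.
5. CONTACT PAIRS. Contact structures are glued along tori.
6. L-SPACE KNOTS. Theorem 1 is proved.

The following conventions are used. The symbol $c_0$ denotes a constant that is independent of the filtration under discussion; it can increase between appearances. A foliation is *taut* when every leaf meets a closed transversal. All $\ell^2$-homology is reduced, and dim means von Neumann dimension; see [Lü].

## 1. Filtrations

In Sections 1–4, $N$ and $\rho$ are as in Theorem 2, $G=\pi_1(N)$, and $X$ is the universal cover of the interior of $N$. Fix a $G$-invariant decomposition of $X$ into convex ideal polyhedra [EP]. The words *edge*, *face* and *polyhedron* refer to it.

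### a) Patterns and filtrations

*Part 1*: A *pattern* consists of finitely many disjoint arcs in each face, with matching endpoints along the edges, and a coloring of their complement by $A$ and $B$ that changes across each arc. Arcs are taken up to isotopy rel endpoints. The components of $A$ or $B$ in an edge are *intervals*, and those in a face are *blocks*. Ideal vertices count as points of these. A *strip* is a block with no ideal vertex and exactly two intervals, these on different edges.

Write $A\subset A'$ when this inclusion holds on the edges and intervals that share a block of $A$ also share a block of $A'$. This is equivalent to $B'\subset B$.

The arcs form closed curves on the boundary of each polyhedron. Spanning these by disjoint discs gives a properly embedded surface $\Sigma$, which divides $X$ into regions $|A|$ and $|B|$. The pattern is *normal* when no arc has both ends on one edge.

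*Part 2*: A *filtration* $f$ is a decreasing family of patterns $A_t$, $t\in\mathbb R$, with $\gamma A_t=A_{\rho(\gamma)t}$ for $\gamma\in G$. On each face it must be a left-continuous step function of $t$. The right limit at $t$ is $A_{t+}$, and the limits at the two ends of $\mathbb R$ are $A_{\pm\infty}$. The symbols $t$, $t+$ and $\pm\infty$ are *levels*, and $\Sigma_\tau$ is the *level surface* at level $\tau$. The *opposite* filtration $f^*$ is obtained by exchanging the colors and reversing $\mathbb R$.

The endpoints of all arcs cut each edge into finitely many *slots*; further subdivision is allowed. Given a face $\Phi$ and slots $x,y$ on it, let $f(\Phi,x,y)\in[-\infty,\infty]$ be the supremum of the $t$ for which $x$ and $y$ lie in one block of $A_t$. These *coordinates* determine $f$. The filtrations with given slots form a compact space, ordered by inclusion. The following observation is used repeatedly.

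(1.1) *Suppose that $f_n\to f$. Given a level $\tau$ and finitely many faces, there is $s\in\mathbb R$ such that $A_s(f_n)=A_\tau(f)$ on these faces for all large $n$.*

In every filtration used below, the ideal vertices have one color, the same at all levels. A filtration is *proper* when one of $\Sigma_{\pm\infty}$ is empty and the other consists of one normal link of each ideal vertex. It is *stable* when, at each level:

- each block of $A$ contains an ideal vertex or meets two edges;
- each component of $A$ has a block that contains an ideal vertex or meets three edges.

Let $\mathcal S$ be the following set of stable, proper filtrations. The ideal vertices have color $A$. Each edge $e$ carries a real number $x_e$, and $B_t\cap e$ is a fixed middle interval for $t>x_e$ and is empty otherwise. Each face has at most one block of $B_t$.

*Part 3*: A *minimum* of $f$ is an interval of some $B_{t+}$ that contains no point of $B_t$. Its blocks are taken in $B_{t+}$. It is *free* when it is the only interval of one of its blocks. A *sheet* is a component of the graph whose vertices are the minima and whose edges are the strips that join two minima. A sheet is *closed* when all blocks of its minima are edges of this graph. The minima of $f^*$ are the *maxima* of $f$.

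**Lemma 1.1**: *A proper filtration is normal if and only if it has no free minimum and no free maximum. If it is normal, then distinct minima on an edge have disjoint blocks, and the other interval in a strip of a minimum is also a minimum.*

*Proof of Lemma 1.1*: Among the arcs at all levels that return to an edge, take one that cuts off a smallest segment. It bounds a block with one interval. No arc at another level ends inside this interval, so the interval is a free minimum or maximum.

If the blocks of two minima on an edge meet, the one with the higher level has two intervals on that edge. If the other interval in a strip meets $B_t$, then $B_t$ has a block that meets only one edge. Either event gives a returning arc.

### b) Normal surfaces

Let $Z$ be a finite graph, in $X$ or in $N$, whose vertices lie on edges and whose edges are disjoint normal arcs or strips. On the boundary of each polyhedron it breaks into cycles and paths. Let $\chi(Z)=V-E+F$, where $F$ counts the cycles. Let $\ell$ denote the sum of the exterior dihedral angles along a cycle or path. The interior angles around an edge sum to $2\pi$, so

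$$2\pi\chi(Z)=\sum_{\rm cycles}(2\pi-\ell)+\sum_{\rm paths}(\pi-\ell).\tag{1.2}$$

Every cycle has $\ell\ge2\pi$, with equality only for a *link cycle*, which encircles one ideal vertex [Ri]. So bounds on $-\chi(Z)$ and on the number of paths give a bound on the total length of all paths and non-link cycles.

**Lemma 1.2**:

- *A closed, connected normal surface in $N$ has $\chi<0$ unless it links a cusp. There is no closed normal surface in $X$.*
- *Fix $n$. There is a bound on the size of any compact, connected subsurface of a normal surface in $X$ with $\chi\ge-n$ whose boundary has at most $n$ components and crosses faces at most $n$ times.*

*Proof of Lemma 1.2*: The first assertion follows from (1.2). If $X$ contained a closed normal surface, enclose it by a sphere and normalize this sphere in its complement. The bigons and discs used to normalize miss the normal surface. The result is a normal sphere, contrary to (1.2).

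In the second bullet, (1.2) bounds everything except the link discs. These belong to boundedly many ideal vertices. Project those at one vertex to a horosphere. Their multiplicity is a finitely supported function with bounded total variation, so the planar isoperimetric inequality bounds their number.

### c) Plateaus

Let $W_t$ be the region between disjoint copies of $\Sigma_t$ and $\Sigma_{t+}$, and let $G_t$ be the stabilizer of $t$. The edges, faces and polyhedra give $W_t$ a handle structure. Keep the handles that belong to cells on which $A_t\ne A_{t+}$. The rest of $W_t$ is a product.

The components of the kept part of $W_t/G_t$ are the *plateaus*. There are finitely many up to the action of $G$. Each is a compact sutured manifold $C$, with $R_+\subset\Sigma_{t+}$ and $R_-\subset\Sigma_t$.

An *up-disc* is a compressing disc for $\Sigma_{t+}$ in some $W_t/G_t$, and a *down-disc* is one for $\Sigma_t$. A normal filtration is *essential* when all its level surfaces are unions of planes.

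Suppose that $f$ is essential. A null-homotopic suture then cuts off a product ball from $W_t/G_t$. Add these balls to the plateaus, and discard the components that are such balls. The remaining components are the *cores*. They are irreducible and $\pi_1$-injective, and their sutures and surfaces $R_\pm$ are incompressible.

### d) $\ell^2$-homology

The proof of the next lemma adapts an argument of Linnell for orderable groups [Lin].

**Lemma 1.3**: *Let $\partial:\ell^2(S)\to\ell^2(S')$ be bounded and equivariant, with $S$ and $S'$ free $G$-sets with finitely many orbits. Suppose that their elements have equivariant values in $[-\infty,\infty]$ and that $\partial$ does not decrease values. Let $\operatorname{gr}\partial$ be the part of $\partial$ that preserves values. Then $\operatorname{rank}\partial\ge\operatorname{rank}\operatorname{gr}\partial$.*

*Proof of Lemma 1.3*: Let $V_t$ be the orthogonal complement of $\overline{\partial\ell^2(S_{>t})}$ in $\overline{\partial\ell^2(S_{\ge t})}$. These spaces are mutually orthogonal, and their sum is an invariant subspace of the closure of the image of $\partial$. Projection to the elements of value $t$ maps $V_t$ densely to the image of $\operatorname{gr}\partial$ at that value. The sum of these projections is equivariant and has dense image in that of $\operatorname{gr}\partial$.

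Let $Y$ be the following 2-complex. Its vertices are the slots, with those at an ideal vertex identified to that vertex. Its edges are the triples $(\Phi,x,y)$. It has a 2-cell for each embedded cycle of edges belonging to one polyhedron. A filtration gives each edge its coordinate, each slot $x$ the value $f(\Phi,x,x)$, and each 2-cell the least value on its boundary. This defines subcomplexes $Y_\tau(f)$.

Let $\operatorname{gr}f$ be the $\ell^2$-chain complex of $Y$ relative to the ideal vertices, with the value-preserving part of the differential. Its homology is $H_i(f)$, and $b(f)=\dim H_1(f)$.

In each polyhedron, the components of $Y_\tau(f)$ are simply connected and correspond to those of $|A_\tau|$. So acyclic carriers identify the homology of these two filtered spaces in degrees 0 and 1. In particular, these groups and the maps between them depend only on the intervals, the blocks and their inclusions. Since tori are $\ell^2$-acyclic, a proper $f$ has

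$$H_1(f)=\bigoplus_C H_1^{(2)}(C,R_+),\qquad H_1(f^*)=\bigoplus_C H_1^{(2)}(C,R_-).\tag{1.3}$$

The sums run over the plateaus, and the coefficients are $\ell^2(G)$.

Suppose that no level surface has a compact component. Then the pairs $(C,R_+)$ have no homology in degrees 0 and 3. Their Euler characteristics sum to $\chi(N)=0$. Duality therefore gives $b(f)=b(f^*)$, and this number is zero exactly when every plateau is $\ell^2$-acyclic relative to $R_\pm$.

**Lemma 1.4**: *Given $D$, there is $k(D)$ with the following significance. Let $f$ be proper and normal, with no closed sheet. If $b(f)\le D$, then each edge has at most $k(D)$ minima and maxima. The bound $k(0)$ holds also when $f$ is essential and all its sheets are finite.*

*Proof of Lemma 1.4*: Let $Z$ be the union of the sheets modulo $G$. A face has room for only boundedly many disjoint normal blocks that are not strips. By Lemma 1.1, $Z$ has at most $c_0$ paths.

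Consider a 1-cochain on the sheets whose sum along each cycle and each path is zero. Its extension by zero is a cocycle of $\operatorname{gr}f^*$. Such cochains form a space of dimension at least $E-F-c_0$, and the coboundaries among them have dimension at most $V$. Thus $-\chi(Z)\le b(f^*)+c_0$. In the essential case, make this count with ordinary cochains on each finite sheet. The components of $|B_{t+}|$ are simply connected, so $-\chi(Z)\le c_0$.

Now (1.2) bounds everything except the link cycles. If one corner of a polyhedron holds many link cycles, then so do the adjacent corners at that cusp, with a bounded loss. With enough of them, every corner at the cusp holds one. The minima nearest to the cusp then form a closed sheet, which is excluded. Finally, minima and maxima alternate along an edge.

### e) Standard position

Identify each edge with $(0,1)$ equivariantly. For each edge $e$ of a face $\Phi$, choose equivariantly a homeomorphism $\eta_{e,\Phi}:\partial\Phi-e\to[0,1]$ that matches the ends of $e$.

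Let $x\in e$ be a point of a normal surface, and let $x_\Phi$ be the other end of its arc in $\Phi$. Set $p_0(x)=\frac12$. Define $p_{j+1}(x)$ to be the average over $\Phi\supset e$ of $\eta_{e,\Phi}(p_j(x_\Phi))$, where $p_j(x_\Phi)$ is viewed as a point on the edge of $x_\Phi$.

Suppose that $x<y$ lie on one normal surface or on disjoint ones. Induction gives $p_j(x)\le p_j(y)$, with equality only if the surfaces through $x$ and $y$ run parallel for $j$ steps in all directions.

Let $f$ be normal, with no closed sheet of minima or maxima, and let $d$ exceed the number of orbits of its minima and maxima. Then no two points of one level surface run parallel for $d$ steps. So moving each $x$ linearly to $p_d(x)$ is an isotopy. Its result is denoted by $\pi_d(f)$. These isotopies preserve inclusions between filtrations. Moreover, $\pi_d$ is continuous and its slots depend only on $d$.

Now fix constants as follows. Choose $d_0$ for the bound $k(0)$. Choose $D$ to bound $b$ on $\mathcal S$ and on all filtrations with the slots of $\pi_{d_0}$. Choose $d$ for the bound $k(D)$, and write $\pi=\pi_d$.

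Let $\mathcal C$ be the set of normal filtrations with $\pi(f)=f$ and $b(f)\le D$. Lemma 1.3 shows that $b$ is lower semicontinuous, so $\mathcal C$ is compact. Its elements and their opposites are stable.

**Proposition 1.5**: *Some proper $f\in\mathcal C\cup\mathcal S$ has $b(f)=0$.*

Sections 2 and 3 prove this by contradiction. Both assume that

(1.4) *$b(f)>0$ for every proper $f\in\mathcal C\cup\mathcal S$.*

## 2. Efficient moves

### a) Efficiency

If $f\le f'$, there is a chain map $\operatorname{gr}f\to\operatorname{gr}f'$ that keeps the cells whose value is unchanged and kills the others. Write $f\rightsquigarrow f'$, and call $f'$ an *efficient raising* of $f$, when:

- the mapping cone of this map has $H_1=0$;
- $H^1_c(Y_\tau(f'),Y_\tau(f);\mathbb Z/2)=0$ at each level. (2.1)

This relation is transitive. It implies that $H_1(f)\to H_1(f')$ has dense image, so $b(f')\le b(f)$. An *efficient lowering* is the opposite of an efficient raising of $f^*$.

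Suppose that $f'$ raises some cells by so little that all strict inequalities within a polyhedron persist. The raised cells form a subcomplex $P$ of $\operatorname{gr}f$. The first bullet then asks that $H_0(P)=0$, and that $H_1$ vanish for $P$ with the differential of $\operatorname{gr}f'$.

Call $f'$ a *pruning* of $f$ when, at each level, it is obtained by deleting some intervals of $B$ that contain no ideal vertex, the surviving intervals sharing blocks as before. A pruning of a stable filtration is stable.

**Lemma 2.1**: *Suppose that $f_n\rightsquigarrow f_n'$, all with the same slots, and that $(f_n,f_n')\to(f,f')$. If all are normal, or if each $f_n'$ is a pruning of $f_n$, then $f\rightsquigarrow f'$. Moreover, if $f\rightsquigarrow f'$ are normal, then $\Sigma_\tau(f')$ is incompressible in the region $\Omega$ between it and $\Sigma_\tau(f)$.*

*Proof of Lemma 2.1*: For large $n$, the cone for $(f_n,f_n')$ is an associated graded complex of the cone for $(f,f')$. So Lemma 1.3 gives the first bullet of (2.1).

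For a pruning, a class in the second bullet is determined by its values across the deleted intervals. A non-zero class thus involves only finitely many faces, and (1.1) excludes it.

In the normal case, duality turns the second bullet into $H_2(\Omega,\Sigma_\tau(f');\mathbb Z/2)=0$. Suppose that this holds, and let $F\subset\Omega$ be a compact, connected surface with boundary in $\Sigma_\tau(f')$. Then $F$ and a subsurface $F'\subset\Sigma_\tau(f')$ bound a compact region $\Omega_F$. Since no level surface has a compact component, $H_2(\Omega_F,F')=0$. Hence $\chi(F')\ge\chi(F)$ when $\partial F\neq\emptyset$. Taking $F$ to be a disc proves the last assertion.

Now fix $F$ for the limit pair, and apply this to $(f_n,f_n')$ using (1.1). Lemma 1.2 bounds $F'$ independently of $n$. So $F$ is null-homologous for the limit pair also.

### b) Pruning

**Lemma 2.2**: *Let $u$ be proper. A free minimum or an infinite sheet of $u$ can be raised by an arbitrarily small, non-trivial, efficient pruning. Suppose that $u\le v$ with $v^*$ stable, and that the minimum is free or the sheet is closed. Then the pruning can be kept $\le v$.*

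*Proof of Lemma 2.2*: Let $t$ be the value of the minimum or sheet, and take $s$ slightly above $t$. Raise a free minimum to $s$, and its translates equivariantly.

An infinite sheet contains a chain of minima $I_j$, $j\in\mathbb Z$, with $\gamma I_j=I_{j+n}$ and with $I_0,\dots,I_{n-1}$ in distinct orbits. Choose its direction so that $\rho(\gamma)s\ge s$. Raise $I_0,\dots,I_{n-1}$ to $s$, and their translates equivariantly.

A relative cocycle for (2.1) is determined by its values across the raised intervals. These sum to zero around any block all of whose intervals are raised. So the value across a free minimum is zero, and the values along a chain are equal. A chain that occurs is infinite or ends at a higher interval. Hence a cocycle that is $\ell^2$ or finitely supported vanishes.

Finally, if $v^*$ is stable, then $B_{t+}(v)$ misses every free minimum and closed sheet of $u$.

**Lemma 2.3**: *Assume (1.4).*

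- *If $f_n\rightsquigarrow f_n'$ are proper elements of $\mathcal C$ and $f_n$ has a proper limit, then all limit points of $f_n'$ are proper.*
- *A stable, proper $u$ with $b(u)\le D$ has an efficient pruning $u'$ for which $\pi(u')$ is a proper element of $\mathcal C$.*

*Proof of Lemma 2.3*: First let $f\rightsquigarrow f'$, with $f$ proper and $f'$ normal, and suppose that no two components of $\Sigma_{+\infty}(f')$ are parallel. The summand of $H_1(f')$ at $+\infty$ is the closed image of that of $H_1(f)$, and so it is zero. Thus $\chi(|A_{+\infty}(f')|/G)\ge0$. By Lemma 1.2, $\Sigma_{+\infty}(f')$ is empty or consists of one link of each ideal vertex.

In the first bullet, an improper limit $f'$ therefore has $|A_{+\infty}|$ containing the complement of a neighborhood of the cusps. Being in standard position, it has no finite coordinate. So for large $n$ every finite coordinate of $f_n'$ exceeds that of $f_n$. Then $b(f_n')=0$, contrary to (1.4).

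For the second bullet, fix one face in each orbit. Let $u_c$ be maximal among the efficient prunings for which the finite coordinates of $u$ on these faces stay $\le c$. If some $u_c$ has no free minimum and no closed sheet, take $u'=u_c$.

Otherwise, Lemma 2.2 shows that the bound $c$ is always attained. Let $u_\infty$ be a limit as $c\to\infty$. A returning arc of $u_\infty$, or a component of $B_{+\infty}(u_\infty)$ made of strips, would give $u_c$ a free minimum or closed sheet at bounded height. This could be raised. So the first paragraph applies to $u_\infty$.

This pruning has a new infinite coordinate, so $B_{+\infty}(u_\infty)$ is empty. For large $c$, the least value of $u_c$ on each edge then exceeds all finite coordinates of $u$ on the adjacent faces. Thus $u_c\in\mathcal S$ up to isotopy, and $b(u_c)=0$. This contradicts (1.4).

Call a proper $f\in\mathcal C$ *maximal* when it has no other proper efficient raising in $\mathcal C$. By Lemmas 2.1 and 2.3, every proper element of $\mathcal C$ has a maximal efficient raising. Two further consequences are recorded here.

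(2.2) *If $f$ is maximal and $f_n\to f$ in $\mathcal C$, with each $f_n$ proper, then all proper efficient raisings of the $f_n$ in $\mathcal C$ converge to $f$.*

(2.3) *Suppose that $u_0$ is isotopic to a maximal filtration, and that $u_0\rightsquigarrow u$ with $u$ stable and proper. Then $u$ has a pruning whose level surfaces are normally parallel to those of $u_0$.*

### c) Raising discs and surfaces

Herrmann's theorem [Her] reads as follows. Let $(P,R_+,R_-)$ be an irreducible, balanced sutured manifold with infinite fundamental group, and with incompressible sutures and $R_\pm$. Then $R_\pm$ minimize the Thurston norm if and only if $H_*^{(2)}(P,R_-)=0$. A one-sided version is needed.

**Lemma 2.4**: *Let $(P,R,R')$ satisfy these hypotheses except that it need not be balanced. If $R$ is norm minimizing, then $H_1^{(2)}(P,R')=0$.*

*Proof of Lemma 2.4*: Double $P$ along $R'$. Take a norm minimizing, incompressible surface in the double in the class of $R$, meeting $R'$ in essential circles. Reflect one half into $P$, and isotope so that the two halves meet in no inessential circle. Oriented cut and paste gives an embedded surface in $P$ in the class of $R$, with the same Euler characteristic and with no spheres or discs. So the double is taut, and it is acyclic relative to $R$.

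It follows that $H_2^{(2)}(P,R)$ is a quotient of $H_3^{(2)}(P,R')=0$. Duality finishes the proof. (If $R$ or $R'$ is empty, the double has empty or toral boundary and is acyclic by [Lü, Theorem 4.1].)

**Proposition 2.5**: *Let $f$ be maximal. Then its sheets are finite and it has no up-disc. Suppose also that $f$ is essential and that $C$ is a core at value $t$ with $H_1^{(2)}(C,R_-)\ne0$. Then $\pi_1(C)$ fixes no point in some interval $(t,t+\varepsilon)$.*

*Proof of Proposition 2.5*: The assertion about sheets follows from Lemma 2.2 and (2.3). The rest has two steps. Each starts with a small isotopy of $f$ that gives positive length to the edge segments in a given compact part of $W_t/G_t$.

Step 1: Let $\Delta$ be an up-disc. The usual bigon moves and disc exchanges do not disturb the normal level surfaces. They arrange that $\Delta$ meets the polyhedra in discs, and that it meets the faces in no closed curves and no arcs returning to an edge.

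Add a thin neighborhood of a lift of $\Delta$ to $A$ at all levels up to some $s$ slightly above $t$. Do so equivariantly, and fill in any block of $B$ that then misses the edges. The resulting filtration $u$ is stable and proper.

The pieces of $|B|$ in each polyhedron are balls cut along discs. So each $|A_\tau(u)|$, and each raised graded piece, is formed by attaching 2-handles and 3-handles. Thus $u$ is an efficient raising. By (2.3), $\Delta$ lies in a product collar of $\Sigma_{t+}$. This is absurd.

Step 2: By Lemma 2.4, $R_+$ is not norm minimizing in $C$. Choose an incompressible, norm minimizing surface $R$ in its class, with the sutures as boundary. After discarding components, $R$ cuts off a submanifold $P\supset R_+$ that misses $R_-$, each of whose components meets $R_+$. Normalize $R$ in the handles of $C$. Adding the lifts of $P$ to $A_{t+}$ gives a normal pattern between $A_{t+}$ and $A_t$.

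Suppose that $\pi_1(C)$ fixes some $s$ slightly above $t$. Then $P$ can be raised to $s$ equivariantly, and the result is stable and proper. Lemma 2.4 gives $H_1^{(2)}(P,R_+)=0$, which is the first bullet of (2.1). The second holds because the lifts of $P$ and $R$ have contractible components. By (2.3), $R$ lies in a collar of $R_+$. This contradicts the fact that its norm is smaller.

## 3. Removing the singularities

### a) Making the level surfaces incompressible

Realize the arcs of the elements of $\mathcal C$ as geodesics. Each face contains only finitely many such geodesics. Choose an invariant triangulation of the faces so that any one level surface crosses each triangle in at most one arc, and let $\Lambda$ be its 1-skeleton. Level surfaces are made disjoint without changing the triangles they cross.

The space $X-\Lambda$ retracts to a graph whose edges are the triangles. The space $\Sigma_\tau-\Lambda$ retracts to a graph that maps to this one injectively on edges. Therefore:

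(3.1) *Two loops in $\Sigma_\tau-\Lambda$ that are homotopic in $X-\Lambda$ are homotopic in $\Sigma_\tau-\Lambda$, or are both null-homotopic there.*

The *size* of a singular disc is its number of intersections with $\Lambda$. Let $m(f)\ge1$ be the least size of a singular disc whose boundary is an essential loop in a level surface of $f$. Thus $f$ is essential exactly when $m(f)=\infty$.

A *test disc* is such a disc of size $m(f)$, with boundary on $\Sigma_\tau$ say, for which the outermost of its other circles on $\Sigma_\tau$ are all inessential. An innermost argument provides one when $m(f)<\infty$. It *rises* or *falls* according as it leaves $\Sigma_\tau$ into $|A_\tau|$ or $|B_\tau|$.

**Lemma 3.1**: *Let $f\in\mathcal C$ be proper. If some test disc rises, then $f$ has a down-disc. If $f$ has a down-disc, then it has one of size and diameter at most $c_0$. The opposite statements hold for up-discs.*

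*Proof of Lemma 3.1*: Take a ball that contains the test disc and, by Lemma 1.2, null-homotopies in the level surfaces for all its inessential circles. List the level surfaces $\Sigma_t,\Sigma_{t+}$ for the values $t$ of $f$ on this ball, together with $\Sigma_\tau$. Consecutive surfaces bound some $W_t$, or are parallel within the ball. By the loop theorem, it is enough to find an essential loop on one of them that is null-homotopic, within the ball, in the region just above it.

A circle in the test disc that does not enclose all its intersections with $\Lambda$ is inessential. The circles that do enclose them all are nested. Let $c_0,c_1,\dots,c_j$ be these circles, read inward from the boundary, up to but excluding the first inessential one. Consecutive ones are homotopic in the region between their surfaces, and $c_j$ is null-homotopic in the region that the disc enters next.

If this last region lies above $c_j$, the loop is found. Otherwise, note that $c_1,\dots,c_j$ all lie above $\Sigma_\tau$. Let $c_i$ be the first of them on the surface of $c_j$. By (3.1) it is homotopic to $c_j$ in that surface. Then $c_{i-1}$ is the desired loop.

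For the second assertion, enlarge each plateau by collars of the discs in $\Sigma_t$ that are bounded by sutures. The lower boundary of the enlarged plateau is $\pi_1$-injective in $\Sigma_t$. So van Kampen's theorem shows that, if a down-disc exists, then one lies in an enlarged plateau. By Lemma 1.2, there are only finitely many enlarged plateaus as $f$ ranges over $\mathcal C$.

In particular, there is a constant $L$ such that $m(f)>L$ implies that $f$ is essential.

**Lemma 3.2**: *Let $f\rightsquigarrow f'$ be proper elements of $\mathcal C$. Suppose that $f$ has no down-disc and $f'$ has no up-disc. Then $m(f')>m(f)$ or $f'$ is essential.*

*Proof of Lemma 3.2*: Suppose that $m(f')$ is finite and at most $m(f)$. By Lemma 3.1, a test disc for $f'$ rises from its surface $\Sigma'=\Sigma_\tau(f')$. Let $\Sigma=\Sigma_\tau(f)$. Replace the interiors of the outermost inessential circles on $\Sigma\cup\Sigma'$ by null-homotopies in these surfaces.

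The circles that remain lie on $\Sigma$ and are essential. Each encloses all intersections with $\Lambda$, so they are nested, and by (3.1) they are homotopic in $\Sigma$. Read inward, they alternately enter and leave $|A_\tau(f)|$. The last one leaves, for otherwise it would bound a rising test disc for $f$.

Each annulus in $|A_\tau(f)|$ can thus be replaced by one in $\Sigma$. The result is a null-homotopy, between $\Sigma$ and $\Sigma'$, of an essential loop of $\Sigma'$. This contradicts Lemma 2.1.

Applying Lemma 2.3 to an element of $\mathcal S$ gives a proper element of $\mathcal C$. Now alternate between maximal efficient lowerings and raisings. Lemma 3.2 and its opposite show that boundedly many steps give an element that is both maximal and essential.

### b) Proof of Proposition 1.5

A *tie* of $f$ is an orbit of pairs of equal coordinates that belong to one polyhedron. Among the maximal, essential filtrations, fix $f$ with the fewest ties. For $w\ge f$, let $j_w:H_1(w^*)\to H_1(f^*)$ be the natural map.

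The condition $j_w=0$ persists when $w$ is raised, since the new map factors through $j_w$. It also persists under an efficient lowering that stays $\ge f$, since $j_w$ is then the composition of a map with dense image and the new map.

Steps 1–3 find maximal, essential filtrations $w\ge f$ arbitrarily near $f$ with $j_w=0$. Step 4 derives a contradiction.

Step 1: Lemma 1.4 and Proposition 2.5 show that $f_0=\pi_{d_0}(f)$ is defined. Perturb it as follows. Raise every finite slot value slightly. For each face and each finite value $t$ of $f_0$ on it, choose $t'>t$ below the new values of its slots that had value $t$. On this face, keep the pattern $A_t$ up to level $t'$. Just above $t'$, use the blocks generated by those of $A_{t+}$ and by adjacency of slots.

This gives filtrations $u_0\to f_0$ with the same slots, in which every finite coordinate has increased. So $H_1(u_0^*)\to H_1(f_0^*)$ is zero.

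Step 2: Define $u_1,u_2,\dots$ in turn. For even $i$, let $u_{i+1}$ be a maximal efficient pruning of $u_i$ subject to a fixed large bound $c$, as in the proof of Lemma 2.3. For odd $i$, let $u_{i+1}^*$ be a maximal efficient pruning of $u_i^*$ subject to $u_{i+1}\ge f_0$.

Each $u_i$ tends to $f_0$ as $u_0$ does. At an odd step this follows by squeezing. At an even step, any limit is an efficient pruning of $f_0$ by Lemma 2.1, and it equals $f_0$ by (2.3). So the bound $c$ is not attained. By Lemma 2.2, the even steps leave no free minimum and no closed sheet of minima, and the odd steps do the same for maxima.

No step increases the number of minima. After an odd step, each minimum contains a minimum from before that step. If their number is unchanged, each contains exactly one, and then no free minimum or closed sheet of minima has appeared.

So after boundedly many steps, $u_i$ is normal with no closed sheet of either kind. Then $v=\pi(u_i)\in\mathcal C$ is near $f$, with $v\ge f$ and $j_v=0$.

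Step 3: Starting from $v$, alternate two operations in $\mathcal C$. The first takes a minimal efficient lowering subject to being $\ge f$. The second takes a maximal efficient raising. Both stay near $f$, the first by squeezing and the second by (2.2).

The result $w$ of the first operation has no down-disc. Suppose that it has one, at value $t$. By Lemmas 3.1 and 1.2, the disc can be taken in a fixed compact set that also contains any disc its boundary could bound in a normal surface. Suppose that $f$ takes the value $t$ on this set. Then $\Sigma_t(w)=\Sigma_t(f)$ there, because $w\ge f$ is near $f$. This is impossible, since $f$ is essential.

So $f$ does not take the value $t$ there. The disc can then be lowered as in Step 1 of the proof of Proposition 2.5 while staying $\ge f$; the preliminary isotopy is chosen to raise $w$. By Lemma 2.2, the subsequent pruning can stay $\ge f$ also. Applying $\pi$ contradicts the minimality of $w$.

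Lemma 3.2 now shows that boundedly many operations give a maximal, essential $w\ge f$ near $f$ with $j_w=0$.

Step 4: Since $w$ is near $f$, every tie of $w$ is a tie of $f$. By the choice of $f$, they have the same ties.

By (1.4) and (1.3), $f$ has a core $C$, at some value $t$, with $H_1^{(2)}(C,R_-)\neq0$. Start with the polyhedra that carry a lift of the corresponding plateau. Add all those that can be reached through faces on which $A_t\ne A_{t+}$, and call the resulting set $Z$.

The coordinates in $Z$ at which $f=t$ are connected by ties. So $w$ takes one value $t'\ge t$ on all of them. The group $\pi_1(C)$ preserves $Z$, so it fixes $t'$. Proposition 2.5 forces $t'=t$.

Thus $\operatorname{gr}w^*$ and $\operatorname{gr}f^*$ have the same direct summand at value $t$ over $Z$. Its $H_1$ is not zero, and $j_w$ is the identity on it. This contradiction proves Proposition 1.5.

## 4. The foliation

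*Proof of Theorem 2*: Take $f$ from Proposition 1.5, replaced by $f^*$ if necessary so that the ideal vertices have color $A$. The proof has four steps.

Step 1: This step arranges that no level surface has a compact component, and that none covers a torus bounding a solid torus in $N$. For $f\in\mathcal C$ this is Lemma 1.2. So let $f\in\mathcal S$.

Fix a finite, symmetric generating set of $G$. Choose a finite set $E$ of edges that meets every orbit, is connected through faces, and meets $aE$ for each generator $a$. Fix $s$ greater than $x_e$ for all $e\in E$. Replace $f$ by a maximal efficient pruning subject to $x_e\le s$ on $E$. It is still in $\mathcal S$ and still has $b=0$.

Every block of $A$ contains an ideal vertex. So a component of $|B_\tau|$ whose frontier is not normal contains a free minimum. By Lemma 2.2, this minimum lies on an edge $e\in\gamma E$ with $x_e=\rho(\gamma)s$. The component therefore contains the middle intervals of all edges of $\gamma E$.

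Some generator has $\rho(a)s<s$, since $G$ has no global fixed point. The component then contains the middle intervals of each $\gamma a^nE$, $n\ge0$, so it is unbounded. Nor is it a lift of a solid torus, for this lift would be preserved by each $\gamma a\gamma^{-1}$. Every component of $|A_\tau|$ contains a cusp. With Lemma 1.2, this proves the assertion.

Step 2: Blow up in $\mathbb R$ the countably many values of $f$. The levels then form a compact ordered set, where $t$ and $t+$ are identified if $t$ is not a value. In each polyhedron, the discs of the level surfaces form finitely many parallel families, each indexed by a closed interval of this set. Placing them accordingly defines a co-oriented lamination of $N$. Remove the cusp neighborhoods, so that $\partial N$ consists of leaves. The complementary regions are the components of the $W_t/G_t$.

Enlarge the plateaus by the compact components of the adjacent products. Each resulting $C$ is $\ell^2$-acyclic relative to $R_\pm$. It is irreducible by Step 1.

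It is also taut. Suppose that a surface $R$ without spheres, whose boundary is the sutures, divides $C$ into $P\supset R_+$ and $Q\supset R_-$. Discard closed components of $R$ until every component of $P$ meets $R_+$ and every component of $Q$ meets $R_-$. Then $b_0^{(2)}(P,R_+)=0$ and $b_2^{(2)}(P,R_+)=b_3^{(2)}(Q,R)=0$. Hence $\chi(R)\le\chi(R_+)=\chi(R_-)$.

A compression of $R_\pm$ must therefore create a sphere. This would make $C$ a solid torus bounded by a leaf, contrary to Step 1. Any incompressible, norm minimizing surface in the class of $R_+$ contains a dividing surface $R$ as above, with a disc for each disc of $R_+$. So the same inequality shows that $R_\pm$ are norm minimizing.

Step 3: By Gabai [G1], each $C$ has a foliation that is tangent to $R_\pm$ and is a suspension on the sutures, and in which each leaf meets a closed transversal or a transverse arc from $R_-$ to $R_+$. The remaining products have non-compact bases, over which any boundary holonomy extends.

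So the lamination extends to a co-oriented foliation of $N$. It has no sphere leaf and no Reeb component. By Novikov's theorem, its torus leaves are incompressible, hence peripheral. The fundamental group of an interior leaf fixes a point of $\mathbb R$. So no interior leaf is a torus.

Step 4: Let $T$ be a boundary torus. Two commuting increasing homeomorphisms of $\mathbb R$ that each have a fixed point have a common one. So some element of $\pi_1(T)$ acts freely. The holonomy of $T$ maps monotonically onto the germ of $\rho|_{\pi_1(T)}$ at $+\infty$. Powers of the free element extend it to an action on a line that maps equivariantly onto $\mathbb R$.

This is the leaf space action of a suspension foliation of $T$. The graph of the developing map of that foliation, pushed toward $+\infty$ by the free element, is a transverse torus parallel to $T$. Cutting along these tori gives a foliation adapted to $\rho$.

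Every boundary point lies on a closed transversal. So a dead-end component would be bounded by closed leaves with total Euler characteristic zero. There are no spheres or tori among the leaves. Hence the foliation is taut.

## 5. Contact pairs

Foliations are taken from now on to have smooth leaves and a Lipschitz tangent plane field. To arrange this, make the holonomy bi-Lipschitz by a change of transverse coordinate as in [DKN], and then smooth the leaves as in [Ca]. Three known results are used.

- Suppose that an incompressible surface has boundary transverse to a taut foliation. Then it is isotopic to one whose only tangencies are finitely many saddles [Th], [G2].
- The plane field of a taut foliation without sphere leaves is a $C^0$-limit of positive contact structures and also of negative ones [Bo], [KR]. Doubling extends this to foliations transverse to a toral boundary.
- A closed 3-manifold with a strongly tight pair has a co-orientable taut foliation [M].

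Here a *strongly tight pair* consists of a positive and a negative co-oriented contact structure $\xi_\pm$ that are positively transverse to one volume preserving vector field. Such a field exists if every point lies on a closed curve positively transverse to both: add together fields supported near finitely many of these curves.

Now give $[0,1]\times T^2$ oriented coordinates $(s,y,z)$. The *fibers* are the circles tangent to $-\partial_y$. The form $w\,dz-dy$ is a positive contact form when $\partial_sw>0$, and a negative one when $\partial_sw<0$. Any plane field transverse to the fibers has this form after a fiber preserving change of coordinates. Its *holonomy* on a torus is the return map $h:\mathbb R\to\mathbb R$ of $dy/dz=w$.

**Lemma 5.1**: *Suppose that positive contact structures, positively transverse to the fibers, are given near $s=0$ and $s=1$. Suppose that their holonomies obey $h_0^q(x)<x+p$ and $h_1^q(x')>x'+p$ for some $x,x'$ and some reduced fraction $p/q$. Then they extend to a positive contact structure on $[0,1]\times T^2$ that is transverse to the fibers. The same holds for negative structures with the inequalities reversed.*

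*Proof of Lemma 5.1*: For a suitable $\epsilon>0$, the map $h_0+\epsilon$ has a periodic orbit of rotation number $p/q$. This gives an increasing sequence with $x_{i+q}=x_i+1$ and $h_0(x_i)<x_{i+p}-\delta$, for some small $\delta>0$. Likewise, there is such a sequence with $h_1(x_i')>x_{i+p}'+\delta$.

Choose a lifted circle diffeomorphism with $\psi(x_i)=x_i'$ and $\psi(x_{i+1}-\delta)=x_i'+\delta$. For $x\in[x_i,x_{i+1}]$,

$$\psi h_0(x)<x_{i+p}'+\delta<h_1\psi(x).$$

So a conjugate of $h_0$ lies below $h_1$. It is therefore the holonomy of a function $w_0$ that lies below the given $w_1$. Change coordinates near $s=0$ accordingly, and interpolate monotonically in $s$.

## 6. L-space knots

This section proves Theorem 1. Let $N$ now be the exterior of $K$, with meridian $\mu$ and longitude $\lambda$, and set $n=2g-1$. The knot is fibered [Ni]. Let $S$ be the fiber, so $\chi(S)=-n$.

The surgeries with $r\ge n$ are L-spaces and have no taut foliation. Roberts [Ro] gives taut foliations for all slopes outside the closed interval between two slopes $1/k$ and $1/(k+1)$. This interval must then be $[1,\infty]$. So it remains to treat $0<r<n$.

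### a) The action

The group $\pi_1(N)$ acts on the circle at infinity of the cusped surface $S$. The action lifts to $\mathbb R$ because $H^2(N)=0$. The peripheral subgroup fixes a point of the circle, and $\lambda$ has translation number $\pm n$. Lifts differ by elements of $H^1(N)$. Choose the orientation and the lift so that $\lambda$ has translation number $-n$ and $\mu$ has translation number $1$.

Cut $N$ along its JSJ tori into pieces $N_i$. These tori are transverse to the fibration. Let $T$ be one of them or $\partial N$, and let $\lambda_T$ be a component of $S\cap T$. This curve bounds a subsurface of $S$ of positive genus, so its translation number is not zero.

The stabilizer of a fixed point of $\lambda_T$ on the circle is a copy of $\mathbb Z^2$ containing $\pi_1(T)$. So the stabilizer of a lift of this point is infinite cyclic. Blow up the orbit of this lift, letting the generator move some points of the inserted interval up and others down. Do this for each $T$, and call the result $\rho$. Then:

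(6.1) *Each $\lambda_T$ acts freely, and some $a_T\in\pi_1(T)$ moves points in both directions. On $\partial N$ this holds for $a_T=n\mu+\lambda$.*

Each $N_i$ has a taut foliation $\mathcal F_i$ adapted to $\rho$. For a hyperbolic piece this is Theorem 2.

Consider a Seifert piece. Companions of L-space knots are L-space knots [HRW], and L-space knots are prime [Krc]. So the piece is a torus knot exterior or a cable space, and it has a singular fiber $x$, with $x^p=h$ the regular fiber. The element $h$ fixes pointwise the limit set of the corresponding subsurface of $S$, and $x$ acts on this set non-trivially, with finite order. So the translation number of $x$ is not an integer, and $h$ acts freely on $\mathbb R$. The flat bundle with fiber $\mathbb R/h$ is the desired foliation, this one horizontal.

One modification is needed, an $I$-bundle replacement as in [GY]. Blow up a countable dense set of leaves of each $\mathcal F_i$. Foliate each inserted product using a faithful, real analytic action of the leaf's fundamental group on an open interval. Afterwards:

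(6.2) *No annulus transverse to $\mathcal F_i$ is foliated by essential closed curves.*

### b) A contact pair on $N$

By (6.1), each boundary torus of $N_i$ is fibered by closed transversals parallel to $\lambda_T$. Take $S_i=S\cap N_i$ to be a union of these fibers near $\partial N_i$, and to have only saddle tangencies with $\mathcal F_i$. Reassemble $N$ and $S$ by inserting a fibered collar at each JSJ torus.

Approximate each $\mathcal F_i$ by contact structures $\xi_\pm$. If the approximation is close, then (6.1) gives both inequalities of Lemma 5.1 at both ends of each collar. So $\xi_\pm$ extend over $N$, transverse to the fibers in the collars. Since the $\mathcal F_i$ are taut, every point of $N$ lies on a closed curve that is positively transverse to both.

Let $e$ be the Euler number of $\xi_+$ on $S$, relative to a section normal to $\partial N$. Let $k_+$ and $k_-$ count the saddles where the co-orientations of $S$ and the foliation agree and disagree. Then

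$$k_++k_-=n,\qquad e=-k_++k_-.\tag{6.3}$$

### c) Floer homology determines the Euler class

**Proposition 6.1**: *$k_-=0$.*

*Proof of Proposition 6.1*: The $(2,2n+1)$-cable of $K$ is an L-space knot [Hed]. Its genus $g'$ obeys $2g'-1=4n+1$. Let $M$ be its $(8n+1)/2$-surgery. The surgery formula of [OS2] gives

$$\operatorname{rank}\widehat{HF}(M)=|H_1(M)|+2.$$

So exactly one Spin$^{\mathbb C}$ structure has non-zero reduced Floer homology. It must be self-conjugate, and so its first Chern class is zero.

Write $M=N\cup Z$. The manifold $Z$ is Seifert fibered over a disc, with singular fibers $x$ and $\kappa$ and with $x^2=\kappa^3=h$. Let $\mu'$ be the meridian of the cable. In the homology of $Z$,

$$h=(2n+1)\mu+2\lambda,\qquad \mu=2\mu',\qquad x=(2n+1)\mu'+\lambda,\qquad \kappa=h-\mu'.\tag{6.4}$$

It follows that $n\mu+\lambda$ is the boundary class $x\kappa h^{-1}$.

Represent $x$ and $\kappa$ by the lifts to $\mathbb R$ of rotations of the hyperbolic plane through $\pi$ and $2\pi/3$, with distant centers. Then $h$ is the unit translation, and $x\kappa h^{-1}$ is a lift with fixed points of a hyperbolic element. This defines a horizontal foliation of $Z$ for which $n\mu+\lambda$ moves points in both directions.

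Under $\rho$, the element $h$ moves every point up, since $(2n+1)-2n>0$. So the foliation on $\partial N$ is positively transverse to a fibration by circles of class $h$. Approximate the foliation of $Z$ by contact structures, and glue them to $\xi_\pm$ using Lemma 5.1. The result is a strongly tight pair on $M$.

Such a pair makes $[-1,1]\times M$ a weak symplectic semi-filling. Cap off one end so that $b^+>0$. By [OS1, Theorem 4.2], the contact invariant of $\xi_+$ has non-zero image in reduced Floer homology. So the Euler class of $\xi_+$ is zero.

On $Z$, the plane field $\xi_+$ is normal to the Seifert fibers. The Poincaré dual of its Euler class on $M$ is therefore

$$e\mu+x+\kappa-h=2(e+n)\mu',$$

by (6.4). The class $\mu'$ generates $H_1(M)=\mathbb Z/(8n+1)$, and $|e|\le n$. Hence $e=-n$, and (6.3) gives $k_-=0$.

### d) Changing the slope

Fix $r\in(0,n)$. Use coordinates near $\partial N$ as in Section 5, with $s$ pointing outward, $y$ along $\lambda$ and $z$ along $\mu$. A linear foliation of slope $r$ then has holonomy $y\mapsto y+1/r$. By (6.1), the holonomies of $\xi_\pm$ have translation number $1/n<1/r$. The four steps that follow change $\xi_-$ so that its translation number exceeds $1/r$, and then fill in $N$.

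Step 1: This step chooses some curves before the approximations $\xi_\pm$ are fixed.

Call a point of $S_i$ *good* if it lies on a closed curve in $S_i$ that is transverse to $\mathcal F_i$. A leaf of the induced foliation of $S_i$ consists of good points unless it is a closed curve or a saddle connection. Closed leaves are essential because there are no centers. By (6.2), the good points are open and dense.

So each point of $N_i$ lies on a closed positive transversal whose negative crossings with $S_i$ are at good points. If the point is in $S_i$, Proposition 6.1 allows the transversal to cross $S_i$ positively there. Near $\partial N_i$ the fibers serve instead.

These conditions are open. So finitely many compact families of such transversals cover $N_i$, and finitely many compact families of closed curves in $S_i$ account for their negative crossings. Take $\xi_\pm$ positively transverse to all of these curves. Take $\xi_-$ generic, so that its characteristic foliation on $S$ is Morse-Smale.

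Step 2: Let $\alpha$ be a contact form for $\xi_-$, and set $\beta=-\alpha|_S$. Fix an area form $\sigma$ on $S$, and define the vector field $\nu$ by $\iota_\nu\sigma=\beta$. By Proposition 6.1, $d\beta>0$ at every zero of $\nu$. The field $\nu$ points outward along $\partial S$, because $\lambda$ moves points down.

The construction that follows is modeled on Giroux's proof of convexity [Gi]. Choose a positive function $F_0$ such that $F_0\,d\beta+\beta\wedge dF_0>0$ near the zeros and the repelling cycles of $\nu$. Choose a function $\ell$ with $\nu(\ell)>0$ off the zeros and cycles [Me]. Arrange that $\ell=1$ on the attracting cycles, and that $\ell\le\frac12$ on $\partial S$, on the zeros and on the repelling cycles.

Set $F=F_0e^{-\theta(\ell)}$ where $\ell<\frac34$, and $F=0$ elsewhere. Here $\theta'$ is a large constant for $\ell\le\frac23$, and it increases so rapidly as $\ell\to\frac34$ that $F$ is smooth. Then

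$$F\,d\beta+\beta\wedge dF=e^{-\theta}\big(F_0\,d\beta+\beta\wedge dF_0+\theta'F_0\,\nu(\ell)\,\sigma\big)\ge0.\tag{6.5}$$

The same inequality holds on the nearby surfaces $S\times\{z\}$ in a thin product neighborhood of $S$. Take $z$ constant on the fibers in the collars.

For a bump function $\varphi(z)\ge0$, set $\alpha'=\alpha+\varphi F\,dz$. By (6.5),

$$\alpha'\wedge d\alpha'=\alpha\wedge d\alpha-\varphi\,(F\,d\beta+\beta\wedge dF)\wedge dz<0.$$

So $\xi_-'=\ker\alpha'$ is a negative contact structure. Since $F>0$ on $\partial S$, its boundary holonomy has translation number greater than $1/r$ when $\int\varphi$ is large.

Step 3: Every point of $N$ still lies on a closed curve that is positively transverse to $\xi_+$ and $\xi_-'$. Indeed, $\alpha'\ge\alpha$ on vectors with $dz\ge0$, so only the negative crossings from Step 1 need repair.

Through such a crossing passes a closed curve in $S$ that is positive for $\xi_\pm$. Its copies in the surfaces $S\times\{z\}$ are positive for $\xi_+$ and $\xi_-'$. Replace the crossing by a path that winds many times along these curves while it descends through the product neighborhood. With enough turns, this path is positive for both.

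Step 4: Near the core of the surgery solid torus, use the contact forms

$$r^{-1}dz-dy\mp\varrho^2\,dz,$$

where $\varrho$ is the distance to the core. They are respectively positive and negative. Both are positive on the fibers and on the core. On a small torus, their holonomies are translations by nearly $1/r$.

The boundary holonomies of $\xi_+$ and $\xi_-'$ have translation numbers respectively below and above $1/r$. So Lemma 5.1 joins them to these two models, transverse to the fibers. The result is a strongly tight pair on $S^3_r(K)$. By [M], this manifold has a co-orientable taut foliation. Theorem 1 is proved.
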